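\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm,centering]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{{\R^d}}
\newcommand{\Zd}{{\mathbb{Z}^d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fe}{\mathfrak{e}}
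\newcommand{\fa}{\mathfrak{a}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\allowdisplaybreaks

\title[L\'evy-type operators in a random medium]{Fundamental solution for non-symmetric L\'evy-type operators in a random medium: the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time behaviour of the fundamental solution of $\partial_t=\LL$, where
$$
\LL f(x):=b(x)\cdot\nabla f(x)+\int_{\Rd}\big(f(x+z)-f(x)-\ind_{|z|<1}\langle z,\nabla f(x)\rangle\big)\frac{\kappa(x,z)}{|z|^{d+\alpha}}\,dz\,,
$$
$1<\alpha<2$, and the coefficients are local functions of an i.i.d.\ field. The drift is super-critical at large scales and is subject to no cancellation condition. If $d>2\alpha-2$, and the disorder is weak and symmetric in law, we prove an almost sure stable limit theorem, construct an invariant density and find the pointwise asymptotics of the fundamental solution. If $d<2\alpha-2$, the limit theorem fails for arbitrarily weak disorder, although the displacement remains of order $t^{1/\alpha}$. This critical dimension was predicted by Fogedby in 1994.
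\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Heat kernels of non-symmetric L\'evy-type operators are by now well understood on bounded time intervals \cite{CZ}, \cite{Jin}, \cite{GS}, \cite{S}, \cite{MS}. In general such operators have neither a reversing measure nor an explicit invariant one, and the estimates given by Levi's method deteriorate as time grows. Szczypkowski \cite{S} names homogenization and stationary distributions among the intended uses of those estimates. We take up these two questions for
\begin{equation}\label{e:L}
\LL f(x):=b(x)\cdot\nabla f(x)+\int_{\Rd}\big(f(x+z)-f(x)-\ind_{|z|<1}\langle z,\nabla f(x)\rangle\big)\kappa(x,z)J(z)\,dz\,,
\end{equation}
where $J(z)=|z|^{-d-\alpha}$, $\alpha\in(1,2)$, and $b$, $\kappa$ are random.

Here is the setting. Let $S$ be a standard Borel space, and let $\PP$ be the law of an i.i.d.\ field $\omega=(\omega_i)_{i\in\Zd}$ with values in $S$, called \emph{the environment}. Fix $\ell\geq1$ and put $Q=[0,1)^d$. A Borel function $\phi(\omega,x)$ is \emph{stationary} if $\phi(\omega,x+j)=\phi(\omega_{\cdot+j},x)$ for $j\in\Zd$. It is \emph{a local field} if, in addition, it depends on $\omega$ only through those $\omega_i$ for which $|x-i|\leq\ell$. We usually omit $\omega$.

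We suppose that $b$ and $\kappa$ are jointly Borel, that $b$ and each $\kappa(\cdot,z)$ are local fields, and that for some $b_0,\kappa_2>0$, $\beta_0\in(0,1]$ and all $\omega,x,y,z$,
\begin{gather}
|b(x)|\leq b_0\,,\quad 1\leq\kappa(x,z)\leq2\,,\quad |b(x)-b(y)|+|\kappa(x,z)-\kappa(y,z)|\leq\kappa_2|x-y|^{\beta_0},\label{e:bdd}\\
\kappa(x,z)=\kappa(x,z/|z|)\qquad\text{if } |z|\geq1\,.\label{e:hom}
\end{gather}
We require symmetry only in law:
\begin{equation}\label{e:sym}
\text{the fields }\big(-b(-x),\kappa(-x,-z)\big)\text{ and }\big(b(x),\kappa(x,z)\big)\text{ have the same distribution.}
\end{equation}
The strength of the disorder is measured by a number $\varepsilon$ such that
\begin{equation}\label{e:weak}
\kappa\leq1+\varepsilon\,,\qquad \EE\sup_{x\in Q}|b(x)|\leq\varepsilon\,.
\end{equation}
Two sets of assumptions will be used.
\begin{itemize}
\item[(W):] \eqref{e:bdd}--\eqref{e:weak} hold, $d>2\alpha-2$, and $\varepsilon\leq\varepsilon_0$;
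\item[(D):] \eqref{e:bdd}--\eqref{e:sym} hold, $d=1$, $\kappa\equiv1$, and $\beta_0=1$.
\end{itemize}
The number $\varepsilon_0=\varepsilon_0(d,\alpha,\ell,b_0)>0$ is produced by the proof. In (D) nothing is assumed to be small. The inequality $d>2\alpha-2$ holds for every $\alpha$ if $d\geq2$, and for $\alpha<3/2$ if $d=1$.

The difficulty lies in \emph{the total drift}, which has an external and an internal part:
$$
v(x):=b(x)+\int_{|z|\geq1}z\,\kappa(x,z)J(z)\,dz\,.
$$
If space is rescaled by $r$ and time by $r^\alpha$, the jump kernel keeps its bounds, while $v(x)$ turns into $r^{\alpha-1}v(rx)$. Thus the range $\alpha>1$, which is sub-critical for short times, is super-critical for long times. In \cite{S} the short-time super-critical case is handled by pointwise cancellation conditions on the internal drift. Their long-time counterpart would be $v\equiv0$. We ask when randomness supplies the cancellation instead.

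A rough count suggests the answer. The average of $v$ over a ball of radius $r$ has size $r^{-d/2}$. In time $r^\alpha$ it causes the displacement $r^{\alpha-d/2}$, which is negligible against $r$ exactly if $d>2\alpha-2$. The count ignores the fact that the drift decides where the process spends its time.

\begin{example}\label{ex:force}
Let $\kappa\equiv1$ and $b(x)=\sum_{i\in\Zd}\omega_i\varphi(x-i)$. Here $\omega_i\in\Rd$ are bounded, symmetric and not identically zero, while $\varphi\in C_c^\infty(\Rd)$ is even, non-negative, and $\varphi(0)>0$. Then $\LL$ generates a L\'evy flight in a random force field. The condition \eqref{e:weak} covers weak forces as well as strong but rare ones.
\end{example}

\begin{example}
Let $b=0$ and $\kappa(x,z)=1+\frac\varepsilon2\big(1+\langle e(x),z/|z|\rangle\big)$, where $e$ is a field of the form given in Example~\ref{ex:force} with $|e|\leq1$. The operator is of the type studied in \cite{GS}, \cite{S}. Its drift is purely internal and is a non-zero multiple of $e$.
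\end{example}

For L\'evy flights in a weak short-range random force field, Fogedby \cite{F} made two predictions on the basis of a one-loop renormalization group computation. First, the disorder is irrelevant for $d>2\alpha-2$ and relevant for $d<2\alpha-2$. Second, the displacement is of order $t^{1/\alpha}$ in every dimension. The latter is in contrast with Sinai's walk \cite{Sinai}. We prove both statements, in the sense made precise in Section~\ref{sec:main}.

The published homogenization theorems for stable-like operators of order $\alpha>1$ known to us rely on a structure that removes the drift or yields an invariant measure. They concern symmetric forms \cite{CCKW1}, even kernels and balanced walks \cite{Schwab}, \cite{CCKW2}, \cite{KKM}, divergence-free drifts \cite{CY}, or periodic media \cite{CCKW3}. Non-balanced walks are allowed in \cite{CCKW2} for $\alpha<1$. For nearest-neighbour walks and diffusions, weak disorder without such structure was treated by Bricmont and Kupiainen \cite{BK} and by Sznitman and Zeitouni \cite{SZ}, for $d\geq3$ and isotropic laws; see also \cite{BZ}. Theorem~\ref{t:ip} is a counterpart of those results for jump processes, and it includes the dimensions one and two.

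Our main tool is an induction on scales. From \cite{BK}, \cite{SZ}, \cite{BZ} we take the principle that isolated bad regions must be tolerated, and from \cite{SZ} the use of couplings that contract a H\"older metric. Regularity is inherited from the limiting operator, in the spirit of \cite{AL}. Fluctuations are estimated by resampling and Green function bounds, as in \cite{GO}. The negative result follows the finite-size argument of \cite{CCFS} and uses Siegmund's duality \cite{Sieg}.

\section{Main results}\label{sec:main}

For every $\omega$ the operator $\LL$ generates a Feller process $X$ with a transition density $p(t,x,y)$, the fundamental solution of $\partial_t=\LL$; see Section~\ref{sec:not}. We write $\bP_x$, $\bE_x$ for the law and expectation of $X$ started at $x$, with $\omega$ fixed. For a process $Y$ we put $Y_t^*:=\sup_{u\leq t}|Y_u|$, and we let $A_t:=\int_0^tv(X_u)\,du$.

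\begin{theorem}\label{t:ip}
Assume {\rm(W)}. There are $\gamma=\gamma(d,\alpha)>0$ and a deterministic even function $\bar\kappa$, homogeneous of degree zero, with $1\leq\bar\kappa\leq1+\varepsilon$, such that the following hold for almost every $\omega$ and all $x\in\Rd$.
\begin{itemize}
\item[(i)] $\bE_xA_t^*\leq t^{1/\alpha-\gamma}$ for all large $t$.
\item[(ii)] As $t\to\infty$, the law of $(t^{-1/\alpha}X_{tu})_{u\geq0}$ under $\bP_x$ converges in the Skorokhod space to that of the symmetric stable process $\bar Z$ with L\'evy measure $\bar\kappa(z)J(z)\,dz$.
\end{itemize}
\end{theorem}

Let $\bar p(t,\cdot)$ be the density of $\bar Z_t$.

\begin{theorem}\label{t:llt}
Assume {\rm(W)}. There are $\gamma=\gamma(d,\alpha)>0$ and a stationary field $\mu$, almost surely continuous and positive, with the following properties.
\begin{itemize}
\item[(1)] (Moments) $\EE\int_Q\mu(y)\,dy=1$, and $\sup_Q\mu$ has finite moments of all orders.
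\item[(2)] (Invariance) Almost surely $\mu(y)\,dy$ is an invariant measure of $X$.
\item[(3)] (Asymptotics) For every $N$, almost surely for all large $t$,
$$
\sup_{|x|,|y|\leq t^N}\big|p(t,x,y)-\bar p(t,y-x)\mu(y)\big|\leq t^{-d/\alpha-\gamma}\,.
$$
\end{itemize}
\end{theorem}

Below the critical dimension the limit theorem fails, even after averaging over $\omega$.

\begin{theorem}\label{t:fail}
Let $d=1$ and $\alpha\in(3/2,2)$, and let $b$, $\kappa$ be any coefficients from Example~\ref{ex:force}. Then the law of $(t^{-1/\alpha}X_{tu})_{u\geq0}$ under $\EE\,\bP_0$ does not converge to that of an $\alpha$-stable L\'evy process as $t\to\infty$.
\end{theorem}

The scale of the displacement is nevertheless unchanged, whatever the strength of the disorder.

\begin{theorem}\label{t:scale}
Assume {\rm(D)}, with any $\alpha\in(1,2)$. There is $c$ such that for all $t,K\geq1$,
$$
\EE\,\bP_0\big(K^{-1}t^{1/\alpha}\leq X_t^*\leq Kt^{1/\alpha}\big)\geq1-cK^{-1/2}\,.
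$$
\end{theorem}

\begin{remark}
We do not decide whether the limit theorem holds in the borderline case $d=1$, $\alpha=3/2$, nor do we identify the limit points for $\alpha>3/2$. Theorems~\ref{t:ip} and~\ref{t:llt} are proved only for weak disorder satisfying \eqref{e:sym}.
\end{remark}

Section~\ref{sec:reg} is deterministic. Assuming that the drift is negligible on a range of scales, we bound the effect of an arbitrary change of the coefficients in a ball of the smallest of those scales. In Section~\ref{sec:multi} this bound is used twice: to extend the range by concentration, and to absorb one bad region. Theorems~\ref{t:ip} and~\ref{t:llt} are proved in Section~\ref{sec:proofs}. The proofs of Theorems~\ref{t:fail} and~\ref{t:scale}, in Section~\ref{sec:one}, are independent of the induction. Section~\ref{sec:app} contains two martingale inequalities.

\section{Notation}\label{sec:not}

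The letter $c$ stands for positive constants that do not depend on $\omega$ and may change from line to line. Events defined by suprema are understood in the completed $\sigma$-field.

We use two known facts, valid under \eqref{e:bdd}. First, the closure of $(\LL,C_c^\infty(\Rd))$ generates a conservative Feller semigroup $(P_t)$ \cite{MS}. Second, this semigroup has a positive continuous density, and
\begin{equation}\label{e:hk}
p(t,x,y)\leq c\,\big(t^{-d/\alpha}\land t|x-y|^{-d-\alpha}\big)\,,\qquad t\leq1\,,
\end{equation}
see \cite{Jin}. The martingale problem is therefore well posed. Consequently $\bP_x$ is measurable in $(\omega,x)$, and we have \emph{locality}: the law of $X$ stopped on leaving an open set depends only on the coefficients in that set \cite[Theorem~4.6.1]{EK}.

We have $X_t=X_0+M_t+A_t$, where $M$ is the compensated sum of the jumps. For a stopping time $\tau$, splitting the jumps at the size $(\bE_x\tau)^{1/\alpha}$ gives
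\begin{equation}\label{e:M}
\bE_xM_\tau^*\leq c\,(\bE_x\tau)^{1/\alpha}\,.
\end{equation}
Let $\tau$ be the exit time from a ball of radius $r$ containing $x$. Every jump of size at least $2r$ leaves the ball. By the L\'evy system formula and \eqref{e:M}, in every environment,
\begin{equation}\label{e:exit}
\bP_x(\tau>t)\leq e^{-ct/r^\alpha}\,,\qquad \bE_x(X-x)_\tau^*+\bE_xA_\tau^*\leq c\,r\,.
\end{equation}
The exit time from $B(x,r)$ is denoted by $\tau(x,r)$.

We thin the jumps by independent coins in two ways. Keeping each jump with probability $1/\kappa$ and compensating, we obtain a stable process $Z$ with L\'evy density $J$. If $\kappa\leq1+\varepsilon$, then as in \eqref{e:M},
\begin{equation}\label{e:thin}
\bE_x|M_t-Z_t|\leq c\,(\varepsilon t)^{1/\alpha}\,.
\end{equation}
Next, put
$$
\nu_r(x):=r^{-d}(1+|x|/r)^{-d-\alpha}\,,\qquad w_r(x):=r^{-d}(1+|x|/r)^{-d-1}\,.
$$
Since $r^{-\alpha}\nu_r\leq J$, we can mark some jumps so that the marked ones have the intensity $r^{-\alpha}\nu_r(z)\,dz\,dt$. We call them \emph{$r$-marked}. We note that $\nu_r*\nu_r\leq c\,\nu_r$, and that $w_r*w_s\leq c\,w_s$ for $r\leq s$. The density of $Z_{r^\alpha}$ is at most $c\,\nu_r$, and its gradient is at most $c\,r^{-1}\nu_r$.

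The main objects of the paper are
$$
A_t^\phi:=\int_0^t\phi(X_u)\,du\,,\qquad G_s\phi:=\int_0^\infty e^{-t/s^\alpha}P_t\phi\,dt\,,\qquad a(r):=r^{-1}\sup_{x\in\Rd}\bE_xA^*_{r^\alpha}\,.
$$
Integration by parts gives $|\int_0^te^{-\lambda u}\,dA_u^\phi|\leq(A^\phi)_t^*$ for $\lambda\geq0$. Finally,
$$
\theta:=2-\alpha-(\alpha-d)_+\,.
$$
We have $\theta<1$, and $\theta>0$ if and only if $d>2\alpha-2$.

\section{Analysis of the semigroup in a regular environment}\label{sec:reg}

We fix $\delta\in(0,1/2)$ and put $\beta:=1-\delta$. The number $\eta=\eta(d,\alpha,\delta)\in(0,1/16]$ is chosen in the proofs of Lemmas~\ref{l:holder} and~\ref{l:upper}. Constants in this section depend only on $d,\alpha,\delta$.

\begin{defn}
An environment is \emph{regular on $[r,s]$} if $\kappa\leq1+\eta^\alpha$ and $a(\rho)\leq\eta$ for all $\rho\in[r,s]$.
\end{defn}

In such an environment \eqref{e:thin} gives
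\begin{equation}\label{e:close}
\bE_x|X_{\rho^\alpha}-x-Z_{\rho^\alpha}|\leq c(d,\alpha)\,\eta\rho\,,\qquad\rho\in[r,s]\,.
\end{equation}
Also, by Markov's inequality and \eqref{e:M}, there is $c_0=c_0(d,\alpha)\in(0,1)$ such that
\begin{equation}\label{e:stay}
\bP_x\big(X\text{ stays in }B(x,r/2)\text{ and has no $r$-marked jump during }[0,c_0r^\alpha]\big)\geq1/2\,.
\end{equation}

\begin{lemma}\label{l:tail}
Assume that $a(r)\leq1$. Let $\tau$ be the time of the first jump of size at least $r$. Then, with $c=c(d,\alpha)$,
$$
\bP_x(X_\tau\in dy)\leq c\,\nu_r(y-x)\,dy\,,\qquad \bE_x\nu_r(y-X_t)\leq c\,\nu_r(y-x)\,,\quad t\leq r^\alpha\,.
$$
The second inequality also holds with $w_r$ in place of $\nu_r$.
\end{lemma}

\begin{proof}
After rescaling, $r=1$. Write $\nu=\nu_1$. Before time $\tau$ the increment $X_t-x$ is the sum of $A_t$, of the compensated jumps smaller than $1$, and of a term bounded by $ct$. By Lemma~\ref{l:add}(a) and Burkholder's inequality, the $L^q$-norm of this sum is at most $c(q)(1+t)$ for every $q$. Moreover, $\bP_x(\tau>t)\leq e^{-ct}$ and $\nu(y-z)\leq\nu(y)(1+|z|)^{d+\alpha}$. The Cauchy--Schwarz inequality yields
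\begin{equation}\label{e:before}
\bE_x[\nu(y-X_t);\,t<\tau]\leq c\,e^{-t/c}\,\nu(y-x)\,.
\end{equation}
By the L\'evy system formula, for $\lambda\geq0$,
$$
\pi_\lambda(x,dy):=\bE_x[e^{-\lambda\tau};X_\tau\in dy]\leq c\,(1+\lambda)^{-1}\nu(y-x)\,dy\,.
$$
For $\lambda=0$ this is the first claim. For a large fixed $\lambda$ we get $\sum_{k\geq1}\pi_\lambda^k(x,dy)\leq\nu(y-x)\,dy$. Decomposing at the last large jump before $t\leq1$ and using \eqref{e:before},
$$
\bE_x\nu(y-X_t)\leq c\,e^\lambda\sum_{k\geq0}\int\pi_\lambda^k(x,dz)\,\nu(y-z)\leq c\,\nu(y-x)\,.
$$
The last claim follows because $w_1$ is comparable to $w_1*\nu$.
\end{proof}

The next lemma gives almost Lipschitz regularity above the scale $r$.

\begin{lemma}\label{l:holder}
In an environment regular on $[r,s]$ we have, for bounded Borel $f$ and $0<t\leq s^\alpha$,
$$
|P_tf(x)-P_tf(y)|\leq c\,\|f\|_\infty\,(|x-y|+r)^\beta\,t^{-\beta/\alpha}\,.
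$$
\end{lemma}

\begin{proof}
Let $\Psi(0)=0$ and $\Psi(D)=D^\beta+c_1r^\beta$ for $D>0$. We find $K,c_1\geq1$ and $q<1$ with the following property. If $D:=|x-y|>0$ and $K(D\vee r)\leq s$, then there are $t_0\leq K^\alpha(D\vee r)^\alpha$ and a coupling $(Y,Y')$ of $P_{t_0}(x,\cdot)$ and $P_{t_0}(y,\cdot)$ such that
\begin{equation}\label{e:contr}
\bE\,\Psi(|Y-Y'|)\leq q\,\Psi(D)\,.
\end{equation}

Let $D\geq r$ and $t_0=(KD)^\alpha$. By the gradient bound for the stable density, the maximal coupling of $x+Z_{t_0}$ and $y+Z_{t_0}$ has cost at most $cK^{\beta-1}D^\beta$ for the metric $|\cdot|^\beta$. By \eqref{e:close} and the triangle inequality for the Kantorovich distance, there is a coupling with
$$
\bE|Y-Y'|^\beta\leq c\,\big(K^{\beta-1}+(\eta K)^\beta\big)D^\beta\leq D^\beta/2\,,
$$
if $K$ is large and then $\eta$ is small. This gives \eqref{e:contr} with $q=(1/2+c_1)/(1+c_1)$.

Let $D<r$ and $t_0=r^\alpha$. Decomposing at the first $r$-marked jump and using \eqref{e:stay}, we see that both measures dominate
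$$
c\,r^{-d-\alpha}\int_0^{c_0r^\alpha}\!\!\int_{B(x,r)}P_{t_0-u}(z,\cdot)\,dz\,du\,.
$$
Hence they can be coupled so that $Y=Y'$ with probability at least $c_2>0$. Any coupling satisfies $\bE|Y-Y'|^\beta\leq c\,r^\beta$. Thus \eqref{e:contr} holds with $q=1-c_2/2$ if $c_1$ is large.

Now let $\|f\|_\infty=1$, and let $N$ be the supremum of the ratios $t^{\beta/\alpha}|P_tf(x)-P_tf(y)|/\Psi(|x-y|)$ over $x\neq y$ and $0<t\leq s^\alpha$. It is finite. Choose $c_3>K^\alpha$ with $q':=q(1-K^\alpha/c_3)^{-\beta/\alpha}<1$. If $t\geq c_3(D\vee r)^\alpha$, then $P_t=P_{t_0}P_{t-t_0}$ and \eqref{e:contr} bound the ratio by $q'N$. Otherwise the ratio is at most $2c_3^{\beta/\alpha}$. Therefore $N\leq2c_3^{\beta/\alpha}$.
\end{proof}

\begin{lemma}\label{l:upper}
In an environment regular on $[r,s]$ we have
$$
\bE_xw_r(y-X_{\rho^\alpha})\leq c\,(\rho/r)^\delta\,w_\rho(y-x)\,,\qquad\rho\in[r,s]\,.
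$$
\end{lemma}

\begin{proof}
Let $K\geq2$ and $r\leq\rho\leq s/K$. We claim that if $\eta$ is small depending on $K$, then
\begin{equation}\label{e:onestep}
\bP_x\big(X_{(K\rho)^\alpha}\in B(y,\rho)\big)\leq c(d,\alpha)\,\rho^d\,w_{K\rho}(y-x)\,.
\end{equation}
Put $D=1+|x-y|/(K\rho)$, so that $\rho^dw_{K\rho}(y-x)=K^{-d}D^{-d-1}$. Lemma~\ref{l:tail} at the scale $K\rho$ bounds the left side by $cD^{-d-\alpha}$. This suffices if $D^{\alpha-1}\geq K^d$. In the remaining bounded range of $D$ we use \eqref{e:close}. The left side is at most $\bP(x+Z_{(K\rho)^\alpha}\in B(y,2\rho))+c\eta K$, which suffices for small $\eta$.

Since $w_\rho\leq c\rho^{-d}\ind_{B(0,\rho)}*w_\rho$, the inequality \eqref{e:onestep} gives
$$
\bE_xw_\rho(y-X_{(K\rho)^\alpha})\leq c_4\,w_{K\rho}(y-x)\,,\qquad c_4=c_4(d,\alpha)\,.
$$
Fix $K$ with $K^\delta\geq c_4$. Given $\rho\in[r,s]$, let $n\geq0$ be the largest integer with $\sum_{k=1}^n(K^kr)^\alpha\leq\rho^\alpha$, and apply the last inequality $n$ times. The scale $K^nr$ is comparable to $\rho$. The remaining time is covered by at most $K^\alpha+1$ applications of Lemma~\ref{l:tail} at that scale.
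\end{proof}

In the rest of this section $\omega$ and $\omega'$ are $L$-periodic environments, where $L\geq10s$ is an integer. We assume that $\omega$ is regular on $[r,s]$, and that the coefficients in $\omega$ and $\omega'$ agree outside $U$, where
$$
U:=\overline{B(y,r)}+L\Zd\,,\qquad V:=B(y,2r)+L\Zd\,.
$$
No regularity is required of $\omega'$. Primes refer to $\omega'$. We put $\lambda=s^{-\alpha}$ and $\Lambda=s/r$.

By Lemma~\ref{l:upper}, $\|P_{\rho^\alpha}\ind_V\|_\infty\leq c(r/\rho)^{d-\delta}$ for $\rho\in[r,s]$. The norm $\|P_t\ind_V\|_\infty$ does not increase with $t$. Integrating in time, we get
\begin{equation}\label{e:green}
r^{-\alpha}G_s\ind_V\leq c\,\Lambda^{(\alpha-d)_++\delta}\,.
\end{equation}
Let $T_0=0$. Let $S_k$ be the first time after $T_{k-1}$, inclusive, when $X\in U$. Let $T_k$ be the subsequent exit time from the component of $V$ containing $X_{S_k}$. We call $[S_k,T_k)$ \emph{a visit}. The number of visits in $\omega'$ is controlled by the Green function of $\omega$.

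\begin{lemma}\label{l:visits}
We have $\bE_x'\sum_{k\geq1}e^{-\lambda S_k}\leq c\,r^{-\alpha}G_s\ind_V(x)$ for all $x\in\Rd$.
\end{lemma}

\begin{proof}
By locality, the periodic function $h(x):=\bE_xe^{-\lambda S_1}$ is the same in both environments. Put
$$
\fe:=\lambda r^\alpha+\int_\Rd(1-h(z))\,\nu_r(z-y)\,dz\,.
$$
Let $2r\leq|x-y|\leq4r$. Stop the process at the time $\tau$ when it leaves $B(x,r/2)$ or makes an $r$-marked jump. Then $h(x)=\bE_x[e^{-\lambda\tau}h(X_\tau)]$. By \eqref{e:stay} and the L\'evy system formula,
\begin{equation}\label{e:esc}
1-h(x)\geq\bE_x[1-e^{-\lambda\tau}]\vee\bE_x[1-h(X_\tau)]\geq c\,\fe\,.
\end{equation}
In any environment, jumps from $B(y,2r)$ into the annulus $2r\leq|z-y|\leq4r$ have intensity at least $c\,r^{-\alpha}$. Jumps beyond the annulus have intensity at most $c'r^{-\alpha}$. So for $|x-y|\leq r$ the point $X_{T_1}$ lies in the annulus with $\bP_x'$-probability at least $c$. By \eqref{e:esc}, $\bE_x'e^{-\lambda S_2}\leq\bE_x'h(X_{T_1})\leq1-c\,\fe$ on $U$. Therefore
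$$
\bE_x'\sum_{k\geq1}e^{-\lambda S_k}\leq c\,h(x)/\fe\,,\qquad x\in\Rd\,.
$$

Let $g:=\inf_UG_s\ind_V$. Then $G_s\ind_V\geq gh$. For $|x-y|\leq r$ we stop at the time $\tau$ of the first jump of size at least $r$. By \eqref{e:stay} and Lemma~\ref{l:tail},
$$
G_s\ind_V(x)\geq c^{-1}r^\alpha+g\,\bE_x[e^{-\lambda\tau}h(X_\tau)]\geq c^{-1}r^\alpha+g\,(1-c\,\fe)\,.
$$
Taking the infimum, we get $1/\fe\leq c\,r^{-\alpha}g$, and the lemma follows.
\end{proof}

We call $\phi$ \emph{$s$-admissible} if it is a coordinate of $v$, or a real local field with $|\phi|\leq s^{1-\alpha}$.

\begin{proposition}\label{p:infl}
Let $\phi$ be $s$-admissible, with $\phi'=\phi$ outside $U$. Put $u=G_s\phi$ and $u'=G_s'\phi'$. Then for all $x,z\in\Rd$,
\begin{align}
|u(x)-u(z)|&\leq c\,s^{1-\beta}(|x-z|+r)^\beta\,,\label{e:uholder}\\
|u'(x)-u(x)|&\leq c\,s\Lambda^{-\beta}\,r^{-\alpha}G_s\ind_V(x)\,.\label{e:infl}
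\end{align}
\end{proposition}

\begin{proof}
Let $u_t(x):=\bE_x\int_0^te^{-\lambda t'}\phi(X_{t'})\,dt'$. For $r^\alpha\leq t\leq s^\alpha$ we have $|u_t|\leq t^{1/\alpha}$. Since $u=u_{s^\alpha}+e^{-1}P_{s^\alpha}u$, it follows that $|u|\leq2s$. Let $t_k=2^{-k}s^\alpha$, and choose $n$ with $r^\alpha\leq t_n<2r^\alpha$. Then
$$
u=u_{t_n}+\sum_{k=1}^ne^{-\lambda t_k}P_{t_k}u_{t_k}+e^{-1}P_{t_0}u\,.
$$
The first term is at most $2r$. Applying Lemma~\ref{l:holder} to the others and summing a geometric series, we get \eqref{e:uholder}.

By locality, $(u'-u)(x)=\bE_x'[e^{-\lambda S_1}(u'-u)(X_{S_1})]$. For $x\in U$ we have $(u'-u)(x)=\bE_x'[e^{-\lambda T_1}(u'-u)(X_{T_1})]+R(x)$, where
$$
R(x):=\bE_x'\Big[\int_0^{T_1}e^{-\lambda t}\phi'(X_t)\,dt+e^{-\lambda T_1}u(X_{T_1})\Big]-u(x)\,.
$$
By \eqref{e:exit} and \eqref{e:uholder}, $|R|\leq c(r+s\Lambda^{-\alpha}+s\Lambda^{-\beta})\leq c\,s\Lambda^{-\beta}$. Iteration gives $(u'-u)(x)=\bE_x'\sum_ke^{-\lambda S_k}R(X_{S_k})$, and Lemma~\ref{l:visits} yields \eqref{e:infl}.
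\end{proof}

\section{Multiscale analysis of the drift}\label{sec:multi}

In this section we assume \eqref{e:bdd}, \eqref{e:sym}, $\theta>0$ and $\kappa\leq1+\eta^\alpha$. We fix the exponents
\begin{gather*}
\vartheta:=\frac{\theta}{32}\,,\qquad\gamma_1:=\frac{\vartheta(2-\alpha)}4\,,\qquad\gamma_0:=\frac{\gamma_1}5\,,\qquad\gamma_2:=\frac\vartheta\alpha\,,\\
\gamma_3:=\frac{\gamma_0}\alpha\land\gamma_2\land\Big(\frac2\alpha-1\Big)\,,\qquad\gamma_4:=\frac{\gamma_3}{d+3}\,,\qquad\delta:=\frac{\gamma_4}{16(d+1)}\,.
\end{gather*}
In particular $\delta\leq\theta/6$. Constants may now depend also on $\ell$ and $b_0$.

Let $\PP_L$ be the law of the $L$-periodic environment that coincides with $\omega$ on a cube of side $L$ around the origin. For large $L$ and $|x|\leq L/10$, locality allows us to couple the processes in the two environments until they leave $B(0,L/3)$. By \eqref{e:M} and the boundedness of $v$,
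\begin{equation}\label{e:per}
\text{they leave $B(0,L/3)$ before time $t$ with probability at most }c\,(1+t)/L\,.
\end{equation}
We write $\cR(r,s)$ for the event that the periodic environment is regular on $[r,s]$.

\subsection{Extending the range of scales}

\begin{lemma}\label{l:conc}
Let $r\geq c$, $\Lambda\geq1$, $s=\Lambda r$ and $L\geq s^5$. Let $\phi$ be $s$-admissible and $m:=\EE\,G_s\phi(0)$. Then
$$
\PP_L\big(\|G_s\phi-m\|_\infty>c\,s\Lambda^{-\theta/8}\big)\leq L^c\Big(\PP_L(\cR(r,s)^c)+\exp(-\Lambda^{\theta/8})\Big)\,.
$$
If $\phi$ is a coordinate of $v$, then $m=0$.
\end{lemma}

\begin{proof}
Divide $\Zd/L\Zd$ into boxes with sides between $r/(4\sqrt d)$ and $r/\sqrt d$. A change of $\omega$ in the $k$-th box affects local fields only in a set $U_k$ as in Section~\ref{sec:reg}. The corresponding sets $V_k$ have bounded overlap, so $\sum_kr^{-\alpha}G_s\ind_{V_k}\leq c\Lambda^\alpha$.

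Let $F=G_s\phi(j)$, $j\in\Zd$, and let $o_k$ be the oscillation of $F$ in the variables of the $k$-th box. On $\cR(r,s)$, by \eqref{e:infl} and \eqref{e:green},
$$
\sum_ko_k^2\leq c\,s^2\Lambda^{-2\beta}\,\Lambda^\alpha\,\Lambda^{(\alpha-d)_++\delta}=c\,s^2\Lambda^{-\theta+3\delta}\leq c\,s^2\Lambda^{-\theta/2}\,.
$$
This is where the condition $d>2\alpha-2$ enters. We apply Lemma~\ref{l:bd} with $y=4\Lambda^{\theta/8}$ and $|F|\leq c\,s^\alpha$, and sum over the $L^d$ values of $j$. The $\PP_L$-mean of $F$ does not depend on $j$. By \eqref{e:per} it differs from $m$ by at most $c\,s^{2\alpha}/L\leq c$. Points outside $\Zd$ are covered by \eqref{e:uholder}. The last claim follows from \eqref{e:sym}.
\end{proof}

\begin{lemma}\label{l:extend}
Let $\Lambda$ be large and $s=\Lambda r$. If $a(s)\leq1$ and $\|G_sv\|_\infty\leq c\,s\Lambda^{-\theta/8}$, then
$$
a(\rho)\leq(r/\rho)^{\gamma_1}\leq\eta\qquad\text{for}\quad r\Lambda^{1+\vartheta}\leq\rho\leq r\Lambda^{(1+\vartheta)^2}.
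$$
\end{lemma}

\begin{proof}
We have $\Lambda^\vartheta\leq\rho/s\leq\Lambda^{3\vartheta}$. Lemma~\ref{l:add}(b) with $K=(\rho/s)^\alpha$ gives
$$
a(\rho)\leq c\,(s/\rho)^{1-\alpha/2}+c\,(\rho/s)^{\alpha-1}\Lambda^{-4\vartheta}\leq c\,\Lambda^{-2\gamma_1}.
$$
It remains to note that $(1+\vartheta)^2<2$.
\end{proof}

\subsection{The induction}

Each use of Lemma~\ref{l:conc} multiplies the exceptional probability by a power of $L$. To make up for this loss we tolerate one bad region, which squares the probability.

For $j\in\Zd$ let $\cB_j(r)$ be the event that
$$
\bE_xA^*_{\tau(x,r)}>r^{1-\gamma_0}\qquad\text{for some }x\in j+Q\,.
$$
We then call $j$ \emph{$r$-bad}, and we put $q(r):=\PP(\cB_0(r))$. For large $r$, locality shows that $\cB_j(r)$ depends only on $\omega_i$ with $|i-j|\leq2r$.

Let $r$ be large and suppose that $x$ belongs to a cube $j+Q$ with $j$ not $r$-bad. Then $\bP_x(\tau(x,r)\geq c\,r^\alpha)\geq1/2$ by \eqref{e:M}. If there are no $r$-bad sites at all, cut the path at the successive times $\tau(\cdot,r)$. The mean number of pieces begun by time $\rho^\alpha$ is at most $c(\rho/r)^\alpha$. Hence
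\begin{equation}\label{e:nobad}
\text{if no site is $r$-bad, then }\ a(\rho)\leq c\,r^{-\gamma_0}(\rho/r)^{\alpha-1}\ \text{ for }\rho\geq r\,.
\end{equation}

\begin{lemma}\label{l:onebad}
Let $r$ be large and $L=\lceil r^{10}\rceil$. Then
$$
\PP_L\big(\cR(r^{1+\gamma_0/2},r^{1+\gamma_0})^c\big)\leq L^{6d}q(r)^2\,.
$$
\end{lemma}

\begin{proof}
We may assume that $q(r)<L^{-d}$. Sites and distances are taken on the torus. Let $\cF^i$ be generated by the coordinates at distance greater than $6r$ from $i$, and put
$$
\cB_j^*:=\bigcup_i\big\{\PP_L(\cB_j(r)\,|\,\cF^i)\geq L^{-d}\big\}\,.
$$
This event depends only on the coordinates within distance $2r$ of $j$. By Markov's inequality its probability is at most $L^{2d}q(r)$. So, outside an event of probability $L^{6d}q(r)^2$, there is $i$ such that $\cB_j^*$ fails whenever $|j-i|>4r$.

Take such an environment and call it $\omega'$. If $|j-i|\leq4r$, then $\cB_j(r)$ is independent of $\cF^i$. Thus $\PP_L(\bigcup_j\cB_j(r)\,|\,\cF^i)<1$ at $\omega'$. Consequently there is a periodic environment $\omega$ with no $r$-bad sites, whose coefficients agree with those of $\omega'$ outside $\overline{B(i,7r)}+L\Zd$. By \eqref{e:nobad}, $\omega$ is regular on $[r,r^{1+\gamma_0}]$.

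Let $r^{1+\gamma_0/2}\leq\rho\leq r^{1+\gamma_0}$. We use the notation of Section~\ref{sec:reg} with $(i,9r,\rho)$ in place of $(y,r,s)$, and cut the path in $\omega'$ into pieces.

A piece that starts at $x\notin U$ runs until $\tau(x,r)$. It has the same law as in $\omega$, so the mean of $A^*$ over it is at most $r^{1-\gamma_0}$. On average at most $c(\rho/r)^\alpha$ such pieces begin by time $\rho^\alpha$.

A piece that starts in $U$ runs until the end of the current visit. By \eqref{e:exit}, the mean of $A^*$ over it is at most $cr$. By Lemma~\ref{l:visits} and \eqref{e:green}, on average at most $c(\rho/r)^{(\alpha-d)_++\delta}$ such pieces begin by time $\rho^\alpha$. Altogether,
$$
a'(\rho)\leq c\,r^{-\gamma_0(2-\alpha)}+c\,(\rho/r)^{\alpha-2+\delta}\leq\eta\,.\qedhere
$$
\end{proof}

\begin{proposition}\label{p:rec}
There is $C=C(d,\alpha,\ell,b_0)\geq2$ such that for all $r\geq C$,
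$$
q(r^{3/2})\leq r^C\big(q(r)^2+\exp(-r^{1/C})\big)\,.
$$
\end{proposition}

\begin{proof}
Put $R=r^{3/2}$, $L=\lceil r^{10}\rceil$ and $r_1=r^{1+\gamma_0/2}$. Define $\Lambda_k$, $k\geq0$, by $\Lambda_1=r^{\gamma_0/2}$ and $\Lambda_{k+1}=\Lambda_k^{1+\vartheta}$. Lemma~\ref{l:onebad} bounds the probability that $\cR(r_1,r_1\Lambda_1)$ fails.

Apply Lemmas~\ref{l:conc} and~\ref{l:extend} with $(r_1,\Lambda_k)$ in place of $(r,\Lambda)$. Outside an event of probability
$$
L^c\Big(\PP_L\big(\cR(r_1,r_1\Lambda_{k+1})^c\big)+\exp(-\Lambda_0^{\theta/8})\Big)\,,
$$
the event $\cR(r_1,r_1\Lambda_{k+2})$ holds, and $a(\rho)\leq(r_1/\rho)^{\gamma_1}$ for $\rho\in[r_1\Lambda_{k+1},r_1\Lambda_{k+2}]$. We do this for $k=0,1,\ldots$ until the last interval contains $R$. The number of steps depends only on $d$ and $\alpha$, and $L\geq(r_1\Lambda_k)^5$ throughout.

Therefore $a(R)\leq(r_1/R)^{\gamma_1}\leq R^{-\gamma_1/4}$ outside an event whose probability is bounded as in the statement. In that case \eqref{e:exit} and the Markov property give, for all $x$,
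$$
\bE_xA^*_{\tau(x,R)}\leq R\,a(R)\sum_{k\geq0}\bP_x(\tau(x,R)>kR^\alpha)\leq c\,R^{1-\gamma_1/4}\leq R^{1-\gamma_0}\,.
$$
Finally, $\PP_L(\cB_0(R))=q(R)$ by locality.
\end{proof}

We say that a family of events holds \emph{with high probability} if, for every $N$, the complements have probability at most $c(N)L^{-N}$.

\begin{corollary}\label{c:drift}
There is $\varepsilon_0(d,\alpha,\ell,b_0)>0$ such that under {\rm(W)} the following holds. For every $\varsigma>0$, with high $\PP_L$-probability, $a(\rho)\leq c\,\rho^{-\gamma_0}$ for all $\rho\in[L^\varsigma,L^{1/5}]$.
\end{corollary}

\begin{proof}
Let $\tilde q(r):=r^{4C}\big(q(r)\vee\exp(-r^{1/C}/2)\big)$. Proposition~\ref{p:rec} gives $\tilde q(r^{3/2})\leq\tilde q(r)^2$ for $r\geq C$. Fix $r_0\geq C$ so that $r^{4C}\exp(-r^{1/C}/2)\leq1/e$ for $r\geq r_0$.

By \eqref{e:exit}, $\bE_xA^*_{\tau(x,r)}\leq c\,r^\alpha\sup_{B(x,r)}|v|$. Moreover, $|v|\leq|b|+c\varepsilon$. So \eqref{e:weak} and Markov's inequality give $q(r)\leq c(r_0)\varepsilon$ on $[r_0,r_0^{3/2}]$. Choose $\varepsilon_0\leq\eta^\alpha$ so small that $\tilde q\leq1/e$ on this interval.

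Then $\tilde q(r)\leq\exp(-2^n)$ whenever $\log r\geq(3/2)^n\log r_0$. Hence $q(r)$ decays faster than every power of $r$. We conclude by applying \eqref{e:nobad} with dyadic $r\in[L^\varsigma/2,L^{1/5}]$.
\end{proof}

\section{Proofs of Theorems~\ref{t:ip} and~\ref{t:llt}}\label{sec:proofs}

Throughout this section (W) is in force.

\subsection{An ergodic theorem}

\begin{proposition}\label{p:erg}
For local fields $\phi$ with $|\phi|\leq1$, the limit $\bar\phi:=\lim_{s\to\infty}s^{-\alpha}\EE\,G_s\phi(0)$ exists. If $N\geq10$ is fixed and $L=\lceil t^N\rceil$, then with high $\PP_L$-probability, uniformly in $\phi$,
$$
\sup_x\bE_x(A^{\phi-\bar\phi})_t^*\leq c\,t^{1-\gamma_2}\,.
$$
\end{proposition}

\begin{proof}
Let $m(s):=s^{-\alpha}\EE\,G_s\phi(0)$, and let $L$ lie between $s^5$ and a fixed power of $s$. We apply Corollary~\ref{c:drift} and Lemma~\ref{l:conc} to $s^{1-\alpha}\phi$, with $r=\Lambda=s^{1/2}$. With high probability, $\|G_s(\phi-m(s))\|_\infty\leq c\,s^{\alpha-\theta/16}$. Then Lemma~\ref{l:add}(b), with $\sigma\leq2s^\alpha$, gives
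$$
\sup_x\bE_x(A^{\phi-m(s)})_t^*\leq c\,t\,s^{-\theta/16}\,,\qquad t\geq s^{2\alpha}\,.
$$
Using this for $s$ and $s'\in[s,2s]$ in one environment, we obtain $|m(s)-m(s')|\leq c\,s^{-\theta/16}$. So $\bar\phi$ exists and $|m(s)-\bar\phi|\leq c\,s^{-\theta/16}$. It remains to take $s=t^{1/(2\alpha)}$.
\end{proof}

We define $\bar\kappa(z)$ as $\bar\phi$ for $\phi=\kappa(\cdot,z/|z|)$. It is Borel, takes values in $[1,1+\varepsilon]$, and is even by \eqref{e:sym}. For $f$ with $|f(z)|\leq c(|z|^2\land|z|)$, consider the bounded local field
$$
\phi_f(x):=\int_\Rd f(z)\,\kappa(x,z/|z|)J(z)\,dz\,.
$$
By dominated convergence, $\bar\phi_f=\int f\bar\kappa J\,dz$.

\subsection{Proof of Theorem~\ref{t:ip}}

Take $L=\lceil t^{10}\rceil$. By \eqref{e:per}, for $|x|\leq t$ the estimates of Corollary~\ref{c:drift} and Proposition~\ref{p:erg} carry over to the original environment, with an additional error $ct^2/L$. The Borel--Cantelli lemma along integer $t$ gives (i). It also shows that for each $f$ as above, almost surely for all $x$,
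\begin{equation}\label{e:lln}
t^{-1}\bE_x(A^{\phi_f-\bar\phi_f})_t^*\to0\,.
\end{equation}

By (i), it suffices to prove (ii) for $M$ in place of $X$. Let $r=t^{1/\alpha}$, and let $\chi$ be a continuous odd truncation function. We consider the first characteristic of $(M_{tu}/r)_{u\geq0}$, its modified second characteristic, and the integrals against its third characteristic. By \eqref{e:hom}, all of them have the form
$$
\int_0^{tu}\!\!\int_\Rd f(z/r)\,\kappa(X_{t'},z)J(z)\,dz\,dt'=t^{-1}A_{tu}^{\phi_f}+O(u\,r^{\alpha-2})\,.
$$
Here $f$ is $\chi_i(z)-z_i$, or $\chi_i\chi_j$, or a member of a countable convergence-determining family of bounded functions vanishing near zero. By \eqref{e:lln} these quantities converge to the corresponding ones for $\bar Z$, in $\bP_x$-probability and locally uniformly in $u$. This implies convergence in law \cite[Theorem~VIII.2.17]{JS}. \qed

\subsection{Proof of Theorem~\ref{t:llt}}

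Let $t$ be large, $L=\lceil t^{N+d+10}\rceil$, and
$$
r=t^{\delta/d}\,,\qquad R=t^{1/\alpha-\gamma_4}\,,\qquad s=t^{1/\alpha-\gamma_4/2}\,.
$$
In (i) and (ii) we work in the periodic environment. With high probability it is regular on $[r,(2t)^{1/\alpha}]$.

(i) \emph{Low frequencies.} Let
$$
\psi(x,\xi):=\int_\Rd(1-e^{i\xi\cdot z}+i\xi\cdot z)\,\kappa(x,z)J(z)\,dz\,,
$$
and define $\psi_0(\xi)$ in the same way with $\bar\kappa$. The local field $\psi(\cdot,\xi)$ is bounded by $c|\xi|^\alpha$, and its average in the sense of Proposition~\ref{p:erg} is $\psi_0(\xi)+O(|\xi|^2)$.

Put $D_u:=\int_0^u(\psi(X_{t'},\xi)-\psi_0(\xi))\,dt'$. Then $\exp(i\xi\cdot M_{t'}-(u-t')\psi_0(\xi)+D_{t'})$, $t'\leq u$, is a martingale. It is bounded by $e$ until $|D|$ reaches $1$. Optional stopping gives
$$
\big|\bE_xe^{i\xi\cdot(X_u-x)}-e^{-u\psi_0(\xi)}\big|\leq|\xi|\,\bE_xA_u^*+4\,\bE_xD_u^*\,.
$$
The left side is Lipschitz in $\xi$ with constant $ct$, for $u\leq2t$ and $|\xi|\leq1$. We apply Corollary~\ref{c:drift}, and Proposition~\ref{p:erg} on a $t^{-2}$-net of frequencies. With high probability the left side is at most $c\,t^{2\gamma_4-\gamma_3}$ for all $x$, $u\leq2t$ and $|\xi|\leq1/R$.

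Let $g$ be an even Schwartz probability density whose Fourier transform is supported in the unit ball, and let $g_R=R^{-d}g(\cdot/R)$. By Fourier inversion and the gradient bound for $\bar p$, for $u\in[t/2,2t]$,
\begin{equation}\label{e:low}
\big|\bE_xg_R(X_u-z)-\bar p(u,z-x)\big|\leq c\,R^{-d}t^{2\gamma_4-\gamma_3}+c\,R\,t^{-(d+1)/\alpha}\leq c\,t^{-d/\alpha-\gamma_4}\,.
\end{equation}

(ii) \emph{The end of the path.} Fix $y$ and let $f:=p(1+2s^\alpha,\cdot,y)$. By \eqref{e:hk}, $p(1,\cdot,y)\leq c\,r^dw_r(\cdot-y)$. We apply Lemma~\ref{l:upper} on the first time interval of length $s^\alpha$, and Lemmas~\ref{l:tail} and~\ref{l:holder} on the second. This gives
$$
f\leq c\,t^{2\delta}w_s(\cdot-y)\,,\qquad|f(x)-f(z)|\leq c\,t^{2\delta}s^{-d-\beta}(|x-z|+r)^\beta\,.
$$
Hence $|f-f*g_R|\leq c\,t^{2\delta}\big(s^{-d}t^{-\gamma_4/4}\land w_s(\cdot-y)\big)$. The function in brackets varies by a bounded factor on balls of radius $s$. Its integral is at most $c\,t^{-\gamma_4/(4d+4)}=c\,t^{-4\delta}$. By Lemma~\ref{l:upper}, $P_u\ind_{B(z,s)}\leq c\,s^dt^{\delta-d/\alpha}$ for $u\in[t/2,2t]$. Therefore
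$$
P_u|f-f*g_R|\leq c\,t^{-d/\alpha-\delta}\,.
$$
Now let $t'\in[t,2t]$ and $u=t'-1-2s^\alpha$, so that $p(t',x,y)=P_uf(x)$. We have
$$
|\bar p(u,z-x)-\bar p(t',y-x)|\leq c\,t^{-d/\alpha}\big(s^\alpha/t+(|z-y|\,t^{-1/\alpha})^{1/2}\big)\,.
$$
Integrating this inequality and \eqref{e:low} against $f(z)\,dz$, we conclude that
\begin{equation}\label{e:fact}
\Big|p(t',x,y)-\bar p(t',y-x)\int f\Big|\leq c\,t^{-d/\alpha-\delta}\,.
\end{equation}

(iii) \emph{The original environment.} By \eqref{e:hk}, $p(u,z,y)\leq c$ whenever $u\geq1$ or $|z-y|\geq1$. Decompose at the exit from $B(0,L/3)$ and use \eqref{e:per}. For $|x|,|y|\leq t^N$ and $t'\leq2t$, the periodic and the original kernels then differ by at most $ct/L$.

In the original environment put $\mu_t(y):=p(t,y,y)/\bar p(t,0)$. This field is stationary, continuous, and bounded by $c\,t^{d/\alpha}$. By \eqref{e:fact}, with high probability,
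\begin{equation}\label{e:fact2}
|p(t',x,y)-\bar p(t',y-x)\mu_t(y)|\leq c\,t^{-d/\alpha-\delta}\,,\qquad t'\in[t,2t]\,,\quad|x|,|y|\leq t^N.
\end{equation}
In particular $|\mu_{2t}-\mu_t|\leq c\,t^{-\delta}$ on $B(0,t^N)$. So $\mu_{2^n}$ converges to a stationary continuous field $\mu\geq0$, locally uniformly, both almost surely and in every $L^q(\PP)$, $q<\infty$. Statement (3) follows from \eqref{e:fact2} and the Borel--Cantelli lemma, for any $\gamma<\delta$.

(iv) \emph{Properties of $\mu$.} By \eqref{e:fact2},
$$
\EE\,\bP_0(|X_t|\leq t^{1/\alpha})=\int_{|y|\leq t^{1/\alpha}}\bar p(t,y)\,\EE\mu(y)\,dy+o(1)\,.
$$
The function $\EE\mu$ is periodic, so Theorem~\ref{t:ip} gives $\EE\int_Q\mu=1$.

Divide $p(t+u,0,y)=\int p(t,0,x)p(u,x,y)\,dx$ by $\bar p(t,0)$ and let $t\to\infty$. By (3) and Fatou's lemma, $\mu(y)\geq\int\mu(x)p(u,x,y)\,dx$. By stationarity, $\EE\int_Q$ of either side equals $1$. Hence, almost surely, equality holds almost everywhere for integer $u$. The right side does not increase with $u$, so (2) follows.

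Since $p>0$, either $\mu>0$ or $\mu\equiv0$. The second event is shift invariant and has probability less than one, so it is null. \qed

\section{Dimension one}\label{sec:one}

In this section (D) holds. The process solves $dX_t=b(X_t)\,dt+dZ_t$. Since $b$ is Lipschitz, solutions driven by the same $Z$ keep their order.

\subsection{Proof of Theorem~\ref{t:fail}}

Suppose that the rescaled process converges. The limit is symmetric by \eqref{e:sym}. We derive a contradiction in three steps.

(i) \emph{The drift is negligible.} The rescaled processes $X$ and $Z$ have the same jumps. Subtract from each of them the sum of its jumps larger than $\epsilon$. This operation is almost surely continuous under the limiting laws. So both remainders tend to zero in probability, uniformly on $[0,1]$, as $t\to\infty$ and then $\epsilon\to0$. Their difference is the rescaled process $A$. Hence $t^{-1/\alpha}A_t^*\to0$ in $\EE\,\bP_0$-probability. By stationarity and comparison with the two neighbouring integer starting points,
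\begin{equation}\label{e:negl}
\lim_{t\to\infty}\sup_x\EE\,\bP_x(A_t^*>\epsilon t^{1/\alpha})=0\,,\qquad\epsilon>0\,.
\end{equation}

(ii) \emph{A lower bound for occupation measures.} Let $H_r(x,\cdot)$ be the mean occupation measure of $X$ before its first jump of size at least $r$. Fix an integer $K\geq6$ and put
$$
\fa_k:=\int_{|x|<K^k}H_{K^k}(x,\cdot)\,dx\,.
$$
Clearly $\fa_{k+1}\geq\fa_k$.

Let $r=K^k$ and $W=[2r,3r]$. A jump from $W$ into $(-r,r)$ has size between $r$ and $4r$. Follow the path after each such jump until the next jump of size at least $r$. These time intervals are disjoint, so the L\'evy system formula gives
$$
\fa_{k+1}\geq(4r)^{-1-\alpha}\,\fa_{k+1}(W)\,\fa_k\,.
$$
Let $T=(Kr)^\alpha$, and let $\zeta$ be the time of the first jump of size at least $Kr$. We count the times when $|x+Z_t-5r/2|\leq r/4$ and integrate in $x$. This gives
$$
\fa_{k+1}(W)\geq\frac r2\,\bE\int_0^{T\land\zeta}\ind_{|Z_t|\leq Kr/2}\,dt-T\int_{|x|<Kr}\bP_x(A_T^*>r/4)\,dx\,.
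$$
By scaling, the first term equals $c(\alpha)rT$. By \eqref{e:negl}, the mean of the second is $o(rT)$ as $k\to\infty$. Hence $\fa_{k+1}\geq c(\alpha)K^\alpha\fa_k$ with probability tending to one. The proportion of indices $k<n$ for which this fails tends to zero in probability.

Moreover, $\fa_0\geq c\,\ind_{|y|<1/2}\,dy$ for every $\omega$. Indeed, the derivative of the flow $x\mapsto X_t$ is at most $e^{\kappa_2t}$. For small $t$, with probability at least $1/2$, the flow moves no point by $1/2$ or more up to time $t$.

Given $\epsilon>0$, we can therefore fix $K$ so large that, with $R=K^n$,
\begin{equation}\label{e:occ}
\lim_{n\to\infty}\PP\big(\fa_n\geq R^{\alpha-\epsilon}\ind_{|y|<1/2}\,dy\big)=1\,.
\end{equation}

(iii) \emph{The influence of a site.} The operator $H_R$ is the resolvent, at $\lambda=(2/\alpha)R^{-\alpha}$, of the equation driven by $Z$ with the jumps of size at least $R$ removed. Let $\Phi_t$ be the flow of that equation. Take a smooth non-decreasing $g\colon\R\to[0,1]$, constant near $\pm\infty$, with $g'\geq1/(8R)$ on $[-2R,2R]$. Put
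$$
F(\omega):=\frac{\lambda}{4R}\int_{-2R}^{2R}H_Rg(x)\,dx\in[0,1]\,.
$$
By time reversal and the symmetry of the noise, $\Phi_t^{-1}$ has the law of the flow with drift $-b$. Also, $g'(\Phi_t(y))\Phi_t'(y)\,dy$ is the image of $g'(x)\,dx$ under $\Phi_t^{-1}$. Hence the derivative of $H_Rg$ is the density $\tilde m$ of the measure $\int g'(x)H_R(x,\cdot)\,dx$, computed in the environment $-\omega$.

Let $\omega'$ be $\omega$ with $\omega_i$ replaced by an independent copy. Let $m'$ be the density of $\int_{-2R}^{2R}H_R(x,\cdot)\,dx$ in $\omega'$. Duhamel's formula for the two semigroups has an integrand of constant sign. Its Laplace transform gives
$$
F(\omega')-F(\omega)=\frac\lambda{4R}\,(\omega_i'-\omega_i)\int m'(y)\,\varphi(y-i)\,\tilde m(y)\,dy\,.
$$
Let $|i|\leq R$. Both $\omega'$ and $-\omega$ have the law $\PP$, so we may use \eqref{e:occ} shifted by $i$. With probability tending to one, uniformly in $i$, we have $m'\geq R^{\alpha-\epsilon}$ and $\tilde m\geq R^{\alpha-1-\epsilon}/8$ almost everywhere on $(i-1/2,i+1/2)$. Thus, for large $n$,
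$$
\operatorname{Cov}(F,\omega_i)=\tfrac12\,\EE\big[(F(\omega')-F(\omega))(\omega_i'-\omega_i)\big]\geq c\,R^{\alpha-2-2\epsilon}\,.
$$
By Bessel's inequality,
$$
\operatorname{Var}\omega_0\geq\sum_{|i|\leq R}\operatorname{Cov}(F,\omega_i)^2\geq c\,R^{2\alpha-3-4\epsilon}\,.
$$
This is impossible if $4\epsilon<2\alpha-3$ and $n$ is large. \qed

\subsection{Proof of Theorem~\ref{t:scale}}

We first show that no interval can be crossed quickly in both directions. Let $I=(y-3\rho,y+3\rho)$, let $\tau_I$ be the exit time from $I$, and put
$$
\Gamma^+(I):=\sup_{y-2\rho\leq x\leq y-\rho}\frac{\bP_x(X\text{ leaves $I$ to the right})}{\bE_x\tau_I}\,.
$$
Define $\Gamma^-(I)$ by reflection, and let $\Gamma(\rho):=\sup_y\Gamma^+(I)\land\Gamma^-(I)$.

\emph{An attempt} begins when $X$ is in $[y-2\rho,y-\rho]$ and no attempt is running. It ends when $X$ leaves $I$, and it is successful if $X$ leaves to the right. An upcrossing of $I$ without jumps of size at least $\rho$ ends with a successful attempt. By the strong Markov property, for the attempts begun before any stopping time,
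\begin{equation}\label{e:attempts}
\text{the mean number of successes}\ \leq\ \Gamma^+(I)\times\text{their mean total duration}\,.
\end{equation}
The same holds for downcrossings, with $\Gamma^-(I)$.

\begin{lemma}\label{l:slow}
There are an integer $n$ and a constant $c_5$ such that $\Gamma(\rho)\leq c_5\,\rho^{-\alpha}$ for every $\omega$ and all $\rho=(8n)^k$, $k\geq0$.
\end{lemma}

\begin{proof}
Dynkin's formula for a smooth step function gives $\Gamma(1)\leq c$. We prove that for every integer $n\geq1$,
\begin{equation}\label{e:Gamma}
\Gamma(8n\rho)\leq n^{-2}\,\Gamma(\rho)+c\,\rho^{-\alpha}\,.
\end{equation}
Since $\alpha<2$, the lemma then follows by choosing $n$ with $(8n)^\alpha n^{-2}\leq1/2$.

Let $R=8n\rho$ and $I=(y-3R,y+3R)$. Let $h(x)$, $x\in\R$, be the probability of leaving $I$ to the right. It is non-decreasing. By reflection we may assume that $h(y)\leq1/2$. Cut $[y-R,y]$ into $n$ intervals of length $8\rho$. Let $\Delta_k$ be the increment of $h$ over the $k$-th of them, and let $I_k$ be the concentric open interval of length $6\rho$.

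Start $X$ at $x\in[y-2R,y-R]$ and stop it at $\tau_I$. Let $T=\bE_x\tau_I$, and let $T_k$ be the mean time spent in $I_k$. Let $N_k$ be the number of downcrossings of $I_k$, and $N$ the number of jumps of size at least $\rho$. Then $\bE_xN\leq c\rho^{-\alpha}T$. There are at least $N_k$ upcrossings of $I_k$, so \eqref{e:attempts} gives
$$
\bE_xN_k\leq\Gamma(\rho)\,T_k+\bE_xN\,.
$$

Consider the periods that last from an arrival to the right of $I_k$ until the next arrival to the left of $I_k$, or until $\tau_I$. The increments of the bounded martingale $h(X)$ over these periods have a sum of mean zero. Consider a period that neither begins nor ends with a jump of size at least $\rho$. Its increment is at least $-\Delta_k$ if it ends with a downcrossing, and at least $1/2$ if it ends with an exit to the right. Thus
$$
h(x)/2\leq\Delta_k\,\bE_xN_k+2\,\bE_xN\,,\qquad\text{and so}\qquad h(x)\leq2\,\Gamma(\rho)\,\Delta_kT_k+c\,\rho^{-\alpha}T\,.
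$$
We have $\sum_k\Delta_k\leq1/2$ and $\sum_kT_k\leq T$. By the Cauchy--Schwarz inequality, $\Delta_kT_k\leq T/(2n^2)$ for some $k$. This proves \eqref{e:Gamma}.
\end{proof}

We may assume that $K$ is large. If $X_t^*<K^{-1}t^{1/\alpha}$, then no jump before time $t$ exceeds $2K^{-1}t^{1/\alpha}$. This has probability $\exp(-cK^\alpha)$.

For the upper bound, let $\rho$ be a power of $8n$ comparable to $K^{1/2}t^{1/\alpha}$. Let $m$ be the largest integer with $(32m+3)\rho\leq Kt^{1/\alpha}$, so that $m$ is comparable to $K^{1/2}$. Consider the intervals $I$ of length $6\rho$ centred at $8k\rho$, $1\leq k\leq4m$, and call $I$ \emph{slow} if $\Gamma^+(I)\leq c_5\rho^{-\alpha}$. By Lemma~\ref{l:slow} and \eqref{e:sym}, each of them is slow with probability at least $1/2$. By locality these events are independent. So at least $m$ intervals are slow, outside an event of probability $e^{-cm}$.

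Fix $m$ slow intervals. Suppose that $X$ exceeds $Kt^{1/\alpha}$ by time $t$ without a jump of size at least $\rho$. Then each of the intervals has a successful attempt begun before $t$. By \eqref{e:exit} and \eqref{e:attempts}, the mean number of such attempts per interval is at most $c\rho^{-\alpha}(t'+\rho^\alpha\pi')$. Here $t'$ is the mean time spent in the interval before $t$, and $\pi'$ is the probability that $X_t$ lies in it. Summing over the intervals and using Markov's inequality, we get
$$
\bP_0\Big(\sup_{u\leq t}X_u>Kt^{1/\alpha}\Big)\leq c\,t\rho^{-\alpha}+\frac cm\,\rho^{-\alpha}(t+\rho^\alpha)\leq c\,K^{-1/2}\,.
$$
The negative direction is symmetric. \qed

\section{Appendix - Two martingale inequalities}\label{sec:app}

\begin{lemma}\label{l:add}
Let $\phi$ be bounded and Borel, $s>0$, and $\sigma:=\sup_x\bE_x(A^\phi)^*_{s^\alpha}>0$. For all $x$,
\begin{itemize}
\item[(a)] $\bP_x\big((A^\phi)^*_{s^\alpha}\geq2k\sigma\big)\leq2^{-k}$ for $k=1,2,\ldots$;
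\item[(b)] $\bE_x(A^\phi)^*_{Ks^\alpha}\leq c\,\big(K^{1/2}\sigma+K\|G_s\phi\|_\infty\big)$ for $K\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
The functional $A^\phi$ is continuous. Part (a) follows from Markov's inequality and the strong Markov property at the successive times when $A^\phi$ has moved by $2\sigma$.

For (b), let $u=G_s\phi$, so that $|u|\leq2\sigma$. The process
$$
A_t^\phi+u(X_t)-u(X_0)-s^{-\alpha}\int_0^tu(X_{t'})\,dt'
$$
is a martingale. By (a), its increments over time intervals of length $s^\alpha$ have $L^2$-norm at most $c\sigma$. So do the oscillations of $A^\phi$ on those intervals. We apply Doob's inequality at the multiples of $s^\alpha$, and we bound the largest oscillation by the square root of the sum of the squared ones.
\end{proof}

The second lemma is a bounded differences inequality with an exceptional set, cf.\ \cite{W}.

\begin{lemma}\label{l:bd}
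Let $F$ be a function of $n$ independent variables, with $|F|\leq B$. Let $o_k$ be its oscillation in the $k$-th variable, the others being fixed. If $\sum_ko_k^2\leq\sigma^2$ on an event $\cG$, then
$$
\PP(|F-\EE F|>y\sigma)\leq4e^{-y/4}+4nB^2\sigma^{-2}\,\PP(\cG^c)\,,\qquad y\geq1\,.
$$
\end{lemma}

\begin{proof}
Let $\cF_k$ be generated by the first $k$ variables. The $k$-th martingale difference of $F$ is bounded by the predictable variable $\EE[o_k\,|\,\cF_{k-1}]$. The sum of the squares of these bounds is at most $W+W'$, where
$$
W:=\sum_k\EE[o_k^2\ind_\cG\,|\,\cF_{k-1}]\,,\qquad W':=\sum_k\EE[o_k^2\ind_{\cG^c}\,|\,\cF_{k-1}]\,.
$$
By Markov's inequality, $\PP(W'>\sigma^2)\leq4nB^2\sigma^{-2}\PP(\cG^c)$.

Given $\cF_{j-1}$, the sum of the terms of $W$ with $k\geq j$ has mean at most $\sigma^2$. Expanding $W^m$ and conditioning successively, we get $\EE W^m\leq m!\,\sigma^{2m}$. Hence $\PP(W>y\sigma^2)\leq2e^{-y/2}$.

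Finally, Azuma's inequality with predictable bounds gives
$$
\PP\big(|F-\EE F|>y\sigma,\ W+W'\leq2y\sigma^2\big)\leq2e^{-y/4}\,.\qedhere
$$
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AL} M.~Avellaneda and F.-H.~Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.}, 40, 1987.

\bibitem{BZ} E.~Bolthausen and O.~Zeitouni. Multiscale analysis of exit distributions for random walks in random environments. \emph{Probab. Theory Related Fields}, 138, 2007.

\bibitem{BK} J.~Bricmont and A.~Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.}, 142, 1991.

\bibitem{CCFS} J.~T.~Chayes, L.~Chayes, D.~S.~Fisher, and T.~Spencer. Finite-size scaling and correlation lengths for disordered systems. \emph{Phys. Rev. Lett.}, 57, 1986.

\bibitem{CCKW1} X.~Chen, Z.-Q.~Chen, T.~Kumagai, and J.~Wang. Homogenization of symmetric stable-like processes in stationary ergodic media. \emph{SIAM J. Math. Anal.}, 53, 2021.

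\bibitem{CCKW3} X.~Chen, Z.-Q.~Chen, T.~Kumagai, and J.~Wang. Periodic homogenization of nonsymmetric L\'evy-type processes. \emph{Ann. Probab.}, 49, 2021.

\bibitem{CCKW2} X.~Chen, Z.-Q.~Chen, T.~Kumagai, and J.~Wang. Quenched invariance principle for long range random walks in balanced random environments. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.}, 57, 2021.

\bibitem{CY} X.~Chen and K.~Yin. Stochastic homogenization of stable-like process with divergence free drift. arXiv:2505.15300.

\bibitem{CZ} Z.-Q.~Chen and X.~Zhang. Heat kernels and analyticity of non-symmetric jump diffusion semigroups. \emph{Probab. Theory Related Fields}, 165, 2016.

\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz. \emph{Markov Processes: Characterization and Convergence}. Wiley, 1986.

\bibitem{F} H.~C.~Fogedby. L\'evy flights in random environments. \emph{Phys. Rev. Lett.}, 73:2517, 1994.

\bibitem{GO} A.~Gloria and F.~Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.}, 39, 2011.

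\bibitem{GS} T.~Grzywny and K.~Szczypkowski. Heat kernels of non-symmetric L\'evy-type operators. \emph{J. Differential Equations}, 267, 2019.

\bibitem{JS} J.~Jacod and A.~N.~Shiryaev. \emph{Limit Theorems for Stochastic Processes}. Springer, second edition, 2003.

\bibitem{Jin} P.~Jin. Heat kernel estimates for non-symmetric stable-like processes. arXiv:1709.02836.

\bibitem{KKM} T.~Klimsiak, T.~Komorowski, and L.~Marino. Homogenization of stable-like operators with random, ergodic coefficients. arXiv:2402.04752.

\bibitem{MS} J.~Minecki and K.~Szczypkowski. Non-symmetric L\'evy-type operators. arXiv:2112.13101.

\bibitem{Schwab} R.~W.~Schwab. Stochastic homogenization for some nonlinear integro-differential equations. \emph{Comm. Partial Differential Equations}, 38, 2013.

\bibitem{Sieg} D.~Siegmund. The equivalence of absorbing and reflecting barrier problems for stochastically monotone Markov processes. \emph{Ann. Probab.}, 4, 1976.

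\bibitem{Sinai} Ya.~G.~Sinai. The limiting behavior of a one-dimensional random walk in a random medium. \emph{Theory Probab. Appl.}, 27, 1982.

\bibitem{S} K.~Szczypkowski. Fundamental solution for super-critical non-symmetric L\'evy-type operators. arXiv:1807.04257.

\bibitem{SZ} A.-S.~Sznitman and O.~Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.}, 164, 2006.

\bibitem{W} L.~Warnke. On the method of typical bounded differences. \emph{Combin. Probab. Comput.}, 25, 2016.

\end{thebibliography}

\end{document}
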